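\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\e}{\varepsilon}
\newcommand{\wk}{\wedge^k}

\begin{document}

\title{\bf Volume contraction and Weyl's law for the Lyapunov exponents\\ of the stochastic Navier--Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Navier--Stokes equations on the two dimensional torus with a white-in-time force acting on all Fourier modes. For every viscosity $\nu>0$ we prove that all Lyapunov exponents are finite and obey Weyl's law, $\lambda_k=-\nu k/\pi+O(k^{3/4+\e})$. The classical upper bounds on the growth of $k$-dimensional volume are therefore asymptotically sharp. We also prove that each exponent depends continuously on $\nu$ and is the limit of the corresponding exponents of the Galerkin truncations. The same results hold for a passive scalar carried by the flow. The proof treats the determinant of the linearized flow on $k$-dimensional subspaces as a holomorphic function of the history of the fluid.
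\end{abstract}

\tableofcontents
\vskip .4in

A dissipative PDE has infinitely many directions in which a solution can be perturbed, and one expects it to have infinitely many Lyapunov exponents. One also expects those of large index to be governed by dissipation alone, so that they are distributed like the eigenvalues of the Laplacian. Such behavior is seen in computations on model equations \cite{Ta}. This paper proves it for the randomly forced Navier--Stokes equations in two dimensions.

Half of the picture has long been known. Ruelle \cite{Ru1} established the existence of the exponents $\lambda_1\ge\lambda_2\ge\cdots$ in Hilbert spaces. Their distribution for viscous fluids was then studied by Ruelle \cite{Ru2}, Lieb \cite{Li}, and Constantin and Foias \cite{CF}, who bounded $\lambda_1+\dots+\lambda_k$ from {\it above} by estimating traces. The general theory gives no bound from below, and allows $\lambda_k=-\infty$ from some index on. This is a real possibility for parabolic equations with time dependent coefficients, whose solutions can decay faster than any exponential \cite{EKZ,Ro}.

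Lower bounds for random systems are recent. After work of Hairer and Rosati on linear SPDEs \cite{HR}, Hairer, Punshon-Smith, Rosati and Yoo \cite{HPRY} proved that $\lambda_1>-\infty$ for the equations considered here when the noise has a power-law spectrum. Their bound is polynomial in the inverse diffusivity. Uniqueness of the stationary law of the projective process has since been proved by Lian, Liu and Lu \cite{LLL} and by Punshon-Smith and Rosati \cite{PR}. These works follow a single tangent direction. We know of no earlier result showing that the whole spectrum is finite.

\bigskip\noindent{\it Determinants and their regularity}
\smallskip

Our argument has a parallel in the approach of Blumenthal and Young \cite{BY} to infinite dimensional dynamics. They view sums of exponents as growth rates of determinants on finite dimensional subspaces, and they control these determinants along orbits through their regularity as functions of the operator. Their Lipschitz estimate requires a bound on the inverse of the operator on the subspace, which in our problem is the very thing to be proved. We use a stronger kind of regularity, namely holomorphic dependence on the path of the fluid.

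This is used as follows. The trace bound persists for complex paths, and it is attained when the fluid is at rest. A holomorphic function that comes close to its upper bound somewhere cannot be very small on most of a ball, even a tiny one. On the other hand, a tiny perturbation of the path hardly changes its law. Together these facts give a nearly sharp lower bound on a time interval of length $T$, with a loss that grows slowly with $T$. To let $T\to\infty$ without further loss, we apply the same argument to a short interval between two long ones, and show that volumes almost multiply across it.

Several ingredients are borrowed. Subharmonicity as a source of lower bounds on exponents goes back to Herman \cite{He}. Combining Cartan's estimate with a doubling of time scales is in the spirit of Goldstein and Schlag \cite{GS}. Shifting the low modes by Girsanov's theorem while the high modes follow is a standard device in this subject \cite{EMS,KS}. Section 4 uses the moment method of Fattorini and Russell \cite{FR}, and can be regarded as a version for $k$-planes of the instability of high frequencies in \cite{HPRY}.

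Section 1 states the results. Section 2 collects estimates on determinants. Section 3 constructs the perturbations of the path, and Section 4 the paths that connect two given $k$-planes. The theorems are proved in Section 5. One lemma of complex analysis is proved in the Appendix.

\section{Statement of Results}

Let $H^s$ be the Sobolev space of complex functions of mean zero on $(\R/2\pi\Z)^2$, with norm $\|\cdot\|_s$. The functions $e_l=e^{il\cdot x}/2\pi$, $l\in\Z^2_*=\Z^2\setminus\{0\}$, form an orthonormal basis of $H^0$, and $\Pi_N$ is the projection onto the modes $|l|\le N$. Put $B(a,b)=-(\nabla^\perp\Delta^{-1}a)\cdot\nabla b$.

\bigskip\noindent{\bf Setting.} The real vorticity $u$ solves
\begin{equation}\label{NS}
du=(\nu\Delta u+B(u,u))\,dt+dW,\qquad W(t)=\sum_{l\in\Z^2_*}\sigma_l\,b_l(t)\,\varphi_l .
\end{equation}
Here $\nu>0$, $\{\varphi_l\}$ is the real trigonometric orthonormal basis, and the $b_l$ are independent Brownian motions. We assume:
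\begin{itemize}
\item[(H1)] $\sum_l|l|^8\sigma_l^2<\infty$;
\item[(H2)] $\sigma_l\ge c|l|^{-\alpha}$ for some $c,\alpha>0$ and all $l$.
\end{itemize}
Under these conditions \eqref{NS} has a unique stationary measure, which is mixing, and the stationary solution satisfies
\begin{equation}\label{mom}
\E\sup_{0\le t\le1}\|u(t)\|_4^p<\infty\qquad\text{for all }p<\infty .
\end{equation}
See \cite[Chapters 2 and 3]{KS}. From now on $u$ is the stationary solution.

Fix $\kappa>0$ and $\theta\in\{0,1\}$, and consider on $H^0$ the linear equation
\begin{equation}\label{lin}
\partial_t\zeta=\kappa\Delta\zeta+K(u(t))\zeta,\qquad K(v)\zeta=B(v,\zeta)+\theta B(\zeta,v).
\end{equation}
For $\theta=1$ and $\kappa=\nu$ this is the linearization of \eqref{NS}. For $\theta=0$ it describes a passive scalar with diffusivity $\kappa$. Let $\lambda_1\ge\lambda_2\ge\cdots\ge-\infty$ be its Lyapunov exponents, repeated according to multiplicity. Write
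$$\Lambda_k=\lambda_1+\dots+\lambda_k,\qquad \Sigma_k=\text{the sum of the $k$ smallest eigenvalues of }-\Delta \text{ on } H^0.$$
Counting lattice points gives $\Sigma_k=k^2/2\pi+O(k^{3/2})$.

\bigskip\noindent{\bf Theorem 1.} {\it Assume (H1) and (H2), and let $\nu,\kappa>0$. Then all Lyapunov exponents of \eqref{lin} are finite. For every $\e>0$,
$$\Lambda_k=-\kappa\Sigma_k+O(k^{3/2+\e})\qquad\text{and}\qquad\lambda_k=-\frac{\kappa}{\pi}\,k+O(k^{3/4+\e}).$$}

The $n$th Galerkin truncation is obtained from \eqref{NS} and \eqref{lin} by replacing $B$ with $\Pi_nB$ and $W$ with $\Pi_nW$, and working in $\Pi_nH^0$. Let $\lambda_k^{(n)}$ be its exponents.

\bigskip\noindent{\bf Theorem 2.} {\it Assume (H1) and (H2). For every $k$, the exponent $\lambda_k$ is a continuous function of $(\nu,\kappa)\in(0,\infty)^2$, and $\lambda_k^{(n)}\to\lambda_k$ as $n\to\infty$.}

\bigskip
Theorem 1 can be restated as a counting law.

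\medskip\noindent{\bf Corollary 3.} {\it As $\lambda\to\infty$, the number of exponents in $[-\lambda,\infty)$ is $\pi\lambda/\kappa+O(\lambda^{3/4+\e})$.}

\medskip
The proof uses (H2) in an essential way, and we make no claim when only finitely many modes are forced. We do not track the constants as $\nu,\kappa\to0$, so the quantitative bound on $\lambda_1$ in \cite{HPRY} is not superseded. Theorem 1 also does not exclude individual solutions of \eqref{lin} that decay superexponentially.

\section{Volume Growth along Complex Paths}

Constants $C,c$ may depend on the noise and on a compact set containing $(\nu,\kappa)$. They never depend on $k$, on lengths of time intervals, or on the parameters $R,N,\delta,\Theta$ below.

\subsection{Determinants and exponents}

Let $J$ be a bounded operator on $H^0$, and let $E$ be a subspace with orthonormal basis $\zeta_1,\dots,\zeta_k$. Put
$$\det(J|E)=\|J\zeta_1\wedge\dots\wedge J\zeta_k\|,\qquad D(E)=\sum_i\|\zeta_i\|_1^2\ \ge\ \Sigma_k .$$
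For real $J$ and $E$, $\det(J|E)$ is the ratio of induced volumes used in \cite{BY}. Its supremum over $E$ is $\|\wk J\|$, the product of the $k$ largest singular values. This product is unchanged when a real operator is complexified.

The space $\wk H^0$ has an orthonormal basis $e_S=\bigwedge_{l\in S}e_l$, indexed by the $k$-element sets $S\subset\Z^2_*$. Define $A$ by $Ae_S=a(S)e_S$, where $a(S)=\sum_{l\in S}|l|^2$. The least eigenvalue of $A$ is $\Sigma_k$, and $\langle A\zeta,\zeta\rangle=D(E)$ for $\zeta=\zeta_1\wedge\dots\wedge\zeta_k$.

Sobolev embedding gives
\begin{equation}\label{bil}
\|K(v)\zeta\|_0+\|K(v)^*\zeta\|_0\le C\|v\|_3\|\zeta\|_1,\qquad\|B(a,b)\|_2\le C\|a\|_3\|b\|_3 .
\end{equation}
Let $I$ be a bounded interval and $v\in L^2(I;H^3)$ a complex path. We write $J(v;I)$ for the solution operator of \eqref{lin} across $I$, with $v$ in place of $u$. It is compact. It is also holomorphic in $v$. Indeed, by \eqref{bil} and the usual energy estimate, the map
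$$\zeta\mapsto(\partial_t\zeta-\kappa\Delta\zeta-K(v)\zeta,\ \zeta(\inf I))$$
is an isomorphism from $L^2(I;H^1)\cap H^1(I;H^{-1})$ onto $L^2(I;H^{-1})\times H^0$, and it is a continuous affine function of $v$.

We divide out the contraction due to the Laplacian and set
$$G(v;I)=e^{\kappa\Sigma_k|I|}\,\wk J(v;I),\qquad Y_T=\log\|G(u;[0,T])\|,\qquad y(T)=\E Y_T .$$
These operators multiply over adjacent intervals, and $\|G(0;I)\|=1$. By the subadditive and multiplicative ergodic theorems \cite{Ru1},
\begin{equation}\label{king}
\Lambda_k+\kappa\Sigma_k=\lim_{T\to\infty}\frac{y(T)}T=\inf_{T}\frac{y(T)}T ,
\end{equation}
where $T$ runs through the positive integers.

\subsection{Upper bound and regularity}

Write $[v]_I=\int_I(\|v\|_3+\|v\|_3^2)\,dt$.

\begin{lem}\label{upper}
(a) Suppose $\det(J(v;I)|E)\ne0$, and let $E(t)$ be the image of $E$ at time $t\in I$. Then
$$\log\det(J(v;I)|E)+\kappa\Sigma_k|I|\le-\frac\kappa2\int_I\big(D(E(t))-\Sigma_k\big)\,dt+Ck^{3/2}[v]_I .$$
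In particular, $\|G(v;I)\|\le\exp(Ck^{3/2}[v]_I)$ for every $v$.

(b) If $|I|\ge1$ and $\rho:=k^{3/2}|I|^{1/2}\|w\|_{L^2(I;H^3)}\le\frac12$, then
$$\|G(v+w;I)-G(v;I)\|\le C\rho\,\exp(Ck^{3/2}[v]_I).$$
\end{lem}

\begin{proof}
(a) This is the classical trace estimate. The derivative of the logarithm of the volume is $-\kappa D+\operatorname{Re}\sum_i\langle K(v)\zeta_i,\zeta_i\rangle$, where $\{\zeta_i\}$ is an orthonormal basis of $E(t)$. Put $X=D-\Sigma_k\ge0$. By \eqref{bil} and $\Sigma_k\le Ck^2$, the sum is at most
$$C\|v\|_3\sqrt{kD}\le Ck^{3/2}\|v\|_3+Ck\|v\|_3^2+\kappa X/2 .$$

(b) For $|z|\le1$ we have $[v+zw/\rho]_I\le2[v]_I+4k^{-3/2}$. Apply the Schwarz lemma to $z\mapsto G(v+zw/\rho;I)-G(v;I)$, using (a), and evaluate at $z=\rho$.
\end{proof}

The next lemma says that the least contracted $k$-plane has moderate frequency at both ends of the interval. It is a form of the Dirichlet quotient estimate of \cite{BT}.

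\begin{lem}\label{freq}
Suppose $|I|\ge1$, $R\ge1$, $\sup_I\|v\|_3\le R$, and $G=G(v;I)$ has norm at least $e^{-M}$, where $M\ge0$. Then there are unit vectors $\phi,\zeta\in\wk H^0$ with $G\phi=\|G\|\zeta$ and $G^*\zeta=\|G\|\phi$ such that
$$\langle A\phi,\phi\rangle,\ \langle A\zeta,\zeta\rangle\le CR^2(M+k^2R^2|I|).$$
\end{lem}

\begin{proof}
Let $\phi$ and $\zeta$ be the wedge products of the first $k$ right and left singular vectors of $J(v;I)$. Let $E$ be the $k$-plane of $\phi$. Lemma \ref{upper}(a) gives $\int_I(D(E(t))-\Sigma_k)\,dt\le C(M+k^{3/2}R^2|I|)$. Hence $D(E(t))\le CR^2(M+k^2R^2|I|)$ for some $t$ within $R^{-2}$ of the right end of $I$.

Let $\pi$ be the orthogonal projection onto $E(t)^\perp$. Differentiating the Gram matrices gives
$$\frac{d}{dt}D(E(t))=-2\operatorname{Re}\sum_i\langle\kappa\Delta\zeta_i+K(v)\zeta_i,\ \pi\Delta\zeta_i\rangle\le\frac1{2\kappa}\sum_i\|K(v)\zeta_i\|_0^2\le CR^2D(E(t)).$$
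Gronwall's inequality yields the bound for $\zeta$. For $\phi$, apply the same argument to the adjoint equation, which also satisfies \eqref{bil}.
\end{proof}

\section{Preparation I: Perturbing the Path}

\subsection{Small values of holomorphic functions}

Let $V$ be a real normed space of dimension $d$. Suppose the norm is extended to the complexification $V_\C$ so that conjugation is an isometry. Fractions of a ball in $V$ refer to the induced volume, that is, to Haar measure.

\begin{lem}\label{remez}
Let $F$ be a holomorphic map from $\{h\in V_\C:\|h\|<100R\}$ to a Banach space. Suppose that $\sup\|F\|\le e^M\|F(h_*)\|$, where $\|h_*\|\le2R$ and $M\ge1$. Let $0<\eta\le R$ and $0<\delta<\frac12$. Then
$$\|F(h)\|\ge\|F(h_*)\|\exp\Big(-CM\log\frac{dR}{\eta\delta}\Big)$$
for all but a fraction $\delta$ of the real ball $\{h\in V:\|h\|\le\eta\}$. The constant $C$ is absolute.
\end{lem}

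The proof is in the Appendix. What matters is that $d$ and $\eta$ enter only through their logarithms.

\subsection{A holomorphic family through the actual path}

Let $R_T$ be the least $R\ge1$ such that
$$\|u(t)\|_4\le R,\qquad\|u(t)-u(t')\|_3\le R|t-t'|^{1/6}\qquad(t,t'\in[0,T]).$$
By \eqref{NS} and \eqref{mom}, the $\frac13$-H\"older norm of $u$ in $H^2$ on a unit interval has all moments. Interpolation with $H^4$ and stationarity then give
\begin{equation}\label{RT}
\E R_T^p\le C_pT\qquad(T\ge1,\ p<\infty).
\end{equation}

Fix an integer $T\ge1$, an interval $I=[a,b]\subset[0,T]$ with integer endpoints, numbers $R\ge1$ and $\delta\in(0,\frac12)$, and an integer $N\ge C_0R$. Here $C_0$ is a large constant. Put $b'=b-1/N$.

Let $V$ be the space of continuous real paths $h:[0,T]\to\Pi_NH^3$ that vanish outside $(a,b')$ and are affine between consecutive multiples of $N^{-6}$. We use the norm $\|h\|=\sup_t\|h(t)\|_3$ on $V$ and $V_\C$. The dimension is $d\le CTN^8$. Set $\eta=\delta T^{-1}N^{-\alpha-7}$, so that
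\begin{equation}\label{logs}
\log\frac{dR}{\eta\delta}\le C\log\frac{TN}\delta .
\end{equation}

Call a complex path $v$ on $I$ {\it admissible} if $\|v(t)\|_4\le1$ and $v$ is $1$-Lipschitz as a map into $H^3$.

\begin{lem}\label{family}
On the event $R_T\le R$ there is a holomorphic map $h\mapsto u^h\in C([0,T];H^3)$, defined for $h\in V_\C$ with $\|h\|<100R$, with the following properties.
\begin{itemize}
\item[(a)] $\sup_t\|u^h(t)\|_3\le CR$. Moreover $u^h=u$ on $[0,a]$, and $\|u^h(t)-u(t)\|_3\le CRe^{-\nu N/4}$ for $t\ge b$.
\item[(b)] For each admissible $v$ there is $h_*$ with $\|h_*\|\le2R$ and
$$\|u^{h_*}-v\|_{L^2(I;H^3)}\le CR^2(|I|/N)^{1/2}.$$
\item[(c)] Let $\mathcal O$ be a Borel set of paths and $\mathcal G\subset\{R_T\le R\}$ an event. Suppose that, on $\mathcal G$, we have $u^h\in\mathcal O$ for at most a fraction $\delta$ of the real ball $\|h\|\le\eta$. Then $\P(u\in\mathcal O)\le2\delta+2\P(\mathcal G^c)$.
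\end{itemize}
\end{lem}

\begin{proof}
We shift the low modes by $h$ and let the high modes adjust. That is, $u^h=u+h+w$, where
\begin{equation}\label{fix}
w(t)=\int_0^te^{\nu(t-s)\Delta}(1-\Pi_N)\big[B(u+h+w,u+h+w)-B(u,u)\big](s)\,ds .
\end{equation}
The operator $e^{\nu t\Delta}(1-\Pi_N):H^2\to H^3$ has norm at most $Ct^{-1/2}e^{-\nu N^2t/2}$. Use the weighted norm
$$\|w\|_*=\sup_te^{\nu N^2(t-b')^+/4}\|w(t)\|_3,$$
for which $\|h\|_*=\|h\|$. By \eqref{bil}, the right side of \eqref{fix} is a $CR/N$-Lipschitz function of $h+w$ on the ball of radius $200R$, and it vanishes when $h+w=0$. For $C_0$ large there is therefore a unique fixed point with $\|w\|_*\le100R$, and
$$\|w\|_*\le CR\|h\|/N .$$
It is a uniform limit of Picard iterates. Hence it is holomorphic in $h$, is real for real $h$, vanishes on $[0,a]$, and depends at time $t$ only on the path up to time $t$. This proves (a).

\smallskip
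(b) Let $h_*$ agree with $\Pi_N(v-u)$ at the grid points in $(a,b')$. Then $\|h_*\|\le R+1$. Outside a subset of $I$ of length $3/N$ we have $\|u+h_*-v\|_3\le CR/N$, by the definition of $R_T$. On that subset the same quantity is at most $CR$. Finally, $\|w(t)\|_3\le CR^2/N$.

\smallskip
(c) Fix a real $h$ with $\|h\|\le\eta$. The construction of $w$ used only the bound $\|u\|_3\le R$. It therefore defines an adapted process up to the first time $t_R$ at which this bound fails. Until then, $u^h$ solves \eqref{NS} with $dW$ replaced by $dW+\gamma\,dt$, where
$$\gamma=\partial_th-\nu\Delta h-\Pi_N[B(u^h,u^h)-B(u,u)].$$
Set $\gamma=0$ after $t_R$. Then $\gamma$ is adapted, lies in the range of $\Pi_N$, and satisfies $\|\gamma\|_0\le CN^6\eta$. By (H2),
$$\int_0^T\sum_l\sigma_l^{-2}\langle\gamma,\varphi_l\rangle^2\,dt\le CTN^{2\alpha+12}\eta^2\le\delta^2$$
when $C_0$ is large.

By Girsanov's theorem there is a probability $\tilde\P$ under which $(u(0),W+\int\gamma)$ has the $\P$-law of $(u(0),W)$. Its density satisfies $\E(d\tilde\P/d\P)^2\le e^{\delta^2}$, so $\tilde\P$ and $\P$ differ by at most $\delta$ on any event. The solution with initial value $u(0)$ driven by $W+\int\gamma$ equals $u^h$ when $R_T\le R$. Consequently
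$$\P(u\in\mathcal O)\le\P(R_T\le R,\ u^h\in\mathcal O)+\P(R_T>R)+\delta .$$
Averaging over $h$ and applying Fubini's theorem proves (c).
\end{proof}

\section{Preparation II: Connecting Two $k$-Planes}

This section is deterministic. Its purpose is the following statement, in which the loss is only a power of the frequency bound $\Theta$.

\begin{prop}\label{connect}
There are constants $\Theta_0$ and $C$ with the following property. Let $\Theta\ge\max(k^2,\Theta_0)$ and $|I|\ge Ck^2\log\Theta$. Let $\zeta,\psi\in\wk H^0$ be unit vectors with $\langle A\zeta,\zeta\rangle,\langle A\psi,\psi\rangle\le\Theta$. Then there is an admissible path $v$ on $I$ such that
$$k^{3/2}[v]_I\le C\qquad\text{and}\qquad|\langle G(v;I)\zeta,\psi\rangle|\ge\Theta^{-Ck^2}.$$
\end{prop}

The path consists of short pulses near the two ends of $I$, with a period of rest between them. The first pulses transfer a small part of $\zeta$ to the lowest modes. The period of rest removes everything else. The last pulses transfer what remains in the direction of $\psi$.

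\subsection{Moving one mode}

A computation shows that $K_p:=K(e^{ip\cdot x})$ acts by
$$K_pe_l=c(p,l)\,e_{l+p},\qquad c(p,l)=(p^\perp\cdot l)\big(\theta|l|^{-2}-|p|^{-2}\big).$$
Hence $K_{-p}^*e_l=c(-p,l+p)\,e_{l+p}$. In both formulas the result is $0$ if $l+p=0$. Call a pair $(l,j)$ {\it regular} if $l$ and $j$ are not parallel and $|j-l|\notin\{|l|,|j|\}$. For a regular pair and $p=j-l$, both $c(p,l)$ and $c(-p,j)$ have modulus at least $(|p|\max(|l|,|j|))^{-2}$.

Let $U(t)=e^{-\kappa t(A-\Sigma_k)}$, and let $\hat K_p$ be the derivation of $\wk H^0$ induced by $K_p$. A {\it pulse} is an admissible path $\beta(t)e^{ip\cdot x}$ on an interval $[0,t_0]$, with $\beta(0)=\beta(t_0)=0$. By Duhamel's formula, its {\it first variation} is
$$Q=\frac{\partial}{\partial z}\Big|_{z=0}G\big(z\beta e^{ip\cdot x};[0,t_0]\big)=\int_0^{t_0}\beta(t)\,U(t_0-t)\hat K_pU(t)\,dt .$$

\begin{lem}\label{pulse}
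Let $\Omega\subset\Z^2_*$ have at most $Ck$ elements, let $l\in\Omega$, and let $(l,j)$ be regular. Suppose that $j$ and all points of $\Omega$ have squared length at most $C\Theta$, and that
\begin{equation}\label{sep}
(l'-l)\cdot(j-l)\ne0\qquad\text{for all }l'\in\Omega\setminus\{l\}.
\end{equation}
Then there is a pulse of duration $|\Omega|\Theta^{-3}$ whose first variation satisfies, for $S\subset\Omega$,
$$Qe_S=0\ \text{ if }l\notin S,\qquad Qe_S=q_S\,e_{(S\setminus\{l\})\cup\{j\}}\ \text{ if }l\in S,\ j\notin S,$$
with $|q_S|\ge\Theta^{-C'k}$. There is also a pulse for which $Q^*$ has these properties.
\end{lem}

\begin{proof}
Put $p=j-l$, $\tau=\Theta^{-3}$ and $t_0=|\Omega|\tau$. For $l'\in\Omega$ let $\mu_{l'}=\kappa(2l'\cdot p+|p|^2)$, and write $\hat\beta(\mu)=\int\beta(t)e^{\mu t}dt$. Then $Qe_S$ is a sum over $l'\in S$ of the terms
$$\pm c(p,l')\,e^{-\kappa t_0(a(S')-\Sigma_k)}\,\hat\beta(\mu_{l'})\,e_{S'},\qquad S'=(S\setminus\{l'\})\cup\{l'+p\}.$$
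The term is absent if $l'+p\in S\cup\{0\}$. We have $t_0a(S')\le C$ and $t_0|\mu_{l'}|\le C$. By \eqref{sep}, $|\mu_{l'}-\mu_l|\ge2\kappa$ for $l'\ne l$.

Let $f(t)=\max(0,\min(t,\tau-t))$, and let $\mathsf s$ denote translation by $\tau$ to the right. Define
$$\beta=c_0\prod_{l'\in\Omega\setminus\{l\}}(\mathsf s-e^{\mu_{l'}\tau})\,f,\qquad\text{so that}\qquad\hat\beta(\mu)=c_0\hat f(\mu)\prod_{l'\in\Omega\setminus\{l\}}(e^{\mu\tau}-e^{\mu_{l'}\tau}).$$
This function is supported in $[0,t_0]$, and its supremum and Lipschitz constant are at most $c_0C^k$. The pulse is thus admissible with $c_0=\Theta^{-Ck}$. Moreover $\hat\beta(\mu_{l'})=0$ for $l'\ne l$, while $|\hat\beta(\mu_l)|\ge c_0(c\tau)^{|\Omega|+1}$. Since $|c(p,l)|\ge c\Theta^{-2}$, the first assertion follows.

For the second, use the pulse $\beta(t_0-t)e^{-ip\cdot x}$. The adjoint of its first variation is given by the same integral, with $\hat K_{-p}^*$ in place of $\hat K_p$.
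\end{proof}

\subsection{Moving $k$ modes}

Call $S$ a {\it ground state} if $a(S)=\Sigma_k$, and let $P_0$ be the orthogonal projection onto the span of the corresponding $e_S$. Since $A$ has integer eigenvalues,
\begin{equation}\label{gap}
\|U(t)-P_0\|\le e^{-\kappa t}.
\end{equation}
All ground states lie in a disc $\Omega_0\subset\Z^2_*$ with at most $Ck$ points. Fix one of them, $S_0=\{l_1,\dots,l_k\}$.

\begin{lem}\label{word}
Let $S=\{j_1,\dots,j_k\}$ satisfy $a(S)\le2\Theta$. There are $2k$ consecutive pulses, each of duration at most $Ck\Theta^{-3}$, such that the time-ordered product $\mathcal Q$ of their first variations satisfies
$$\mathcal QP_0=q\,\langle\,\cdot\,,e_{S_0}\rangle\,e_S,\qquad|q|\ge\Theta^{-Ck^2}.$$
The same is true with $\mathcal Q^*$ in place of $\mathcal Q$, for another choice of pulses.
\end{lem}

\begin{proof}
We choose intermediate points $m_1,\dots,m_k$ successively. Let $\Omega_i=\Omega_0\cup\{m_1,\dots,m_i\}$. We require of $m_i$ that
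\begin{itemize}
\item $m_i\notin\Omega_{i-1}\cup S$, and the pairs $(l_i,m_i)$ and $(m_i,j_i)$ are regular;
\item $(l'-l_i)\cdot(m_i-l_i)\ne0$ for $l'\in\Omega_{i-1}\setminus\{l_i\}$;
\item $(j_{i'}-m_i)\cdot(j_i-m_i)\ne0$ and $(m_i-m_{i'})\cdot(j_{i'}-m_{i'})\ne0$ for $i'<i$.
\end{itemize}
These conditions say that $O(k)$ nonzero polynomials of degree at most two do not vanish at $m_i$. Their product cannot vanish on a square grid whose side exceeds its degree. We can therefore choose $m_i$ within distance $Ck$ of $j_i/2$.

For $i=1,\dots,k$, apply Lemma \ref{pulse} with $\Omega=\Omega_{i-1}$ to move $l_i$ to $m_i$. These $k$ pulses take $e_{S_0}$ to a multiple of $e_{\{m_1,\dots,m_k\}}$. Any other ground state lacks some $l_i$, and it is annihilated at the first such step. Next, for $i=1,\dots,k$, move $m_i$ to $j_i$, using $\Omega=\{j_1,\dots,j_{i-1},m_i,\dots,m_k\}$. Here \eqref{sep} follows from the third requirement. Each of the $2k$ steps contributes a factor of modulus at least $\Theta^{-Ck}$.

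For $\mathcal Q^*$, use the second assertion of Lemma \ref{pulse} and reverse the order of the pulses.
\end{proof}

\begin{proof}[Proof of Proposition \ref{connect}]
At least half of $\|\zeta\|^2$ is carried by the $e_S$ with $a(S)\le2\Theta$, and there are at most $(C\Theta)^k$ such sets. Hence one of them satisfies $|\langle\zeta,e_S\rangle|\ge\Theta^{-Ck}$. Choose $S'$ in the same way for $\psi$.

At the beginning of $I$, place pulses whose product $\mathcal Q_1$ has $\mathcal Q_1^*P_0=q_1\langle\cdot,e_{S_0}\rangle e_S$. At the end of $I$, place pulses whose product $\mathcal Q_2$ has $\mathcal Q_2P_0=q_2\langle\cdot,e_{S_0}\rangle e_{S'}$. Multiply the $i$th pulse by a complex number $z_i$ with $|z_i|\le1$, and call the resulting path $v_z$. It is admissible. The pulses last a total time of at most $Ck^2\Theta^{-3}\le1$, so $k^{3/2}[v_z]_I\le C$.

The pulses occupy disjoint intervals. Therefore
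$$\partial_{z_1}\cdots\partial_{z_{4k}}\big|_{z=0}\,G(v_z;I)=\mathcal Q_2\,U(t)\,\mathcal Q_1\qquad\text{for some }t\ge|I|-1 .$$
Lemma \ref{upper}(a) and Cauchy's inequality on the unit polydisc give $\|\mathcal Q_1\|,\|\mathcal Q_2\|\le C$. Using Cauchy's inequality once more, together with \eqref{gap}, we obtain
$$\max_z|\langle G(v_z;I)\zeta,\psi\rangle|\ \ge\ |q_1q_2|\,|\langle\zeta,e_S\rangle|\,|\langle e_{S'},\psi\rangle|-Ce^{-\kappa(|I|-1)} .$$
The first term is at least $\Theta^{-Ck^2}$. The second is at most half of it if $|I|$ exceeds a large enough multiple of $k^2\log\Theta$.
\end{proof}

\section{Weyl's Law and Stability of the Exponents}

\subsection{Volume growth in finite time}

\begin{prop}\label{finite}
For $\e>0$, $\delta\in(0,\frac12)$ and all integers $k,T\ge1$,
$$\P\big(Y_T<-C_\e k^{3/2}T(kT/\delta)^\e\big)\le4\delta .$$
Consequently $(\E Y_T^2)^{1/2}\le C_\e k^{3/2}T(kT)^\e$.
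\end{prop}

\begin{proof}
By \eqref{RT} we can take $R=C_\e(T/\delta)^{\e/4}$ so that $\mathcal G=\{R_T\le R\}$ has probability at least $1-\delta$. Apply Lemma \ref{family} with $I=[0,T]$ and $N=\lceil C_1k^3T^2R^4\rceil$. On $\mathcal G$, put $F(h)=G(u^h;I)$.

By Lemmas \ref{upper}(a) and \ref{family}(a), $\sup\|F\|\le\exp(Ck^{3/2}TR^2)$. Let $h_*$ be given by Lemma \ref{family}(b) for $v=0$. Then $k^{3/2}T^{1/2}\|u^{h_*}\|_{L^2(I;H^3)}\le CC_1^{-1/2}$. If $C_1$ is large, Lemma \ref{upper}(b) gives $\|F(h_*)\|\ge\|G(0;I)\|-\frac12=\frac12$.

By Lemma \ref{remez} and \eqref{logs},
$$\log\|F(h)\|\ge-Ck^{3/2}TR^2\log(TN/\delta)\ge-C_\e k^{3/2}T(kT/\delta)^\e$$
for all but a fraction $\delta$ of the real ball $\|h\|\le\eta$. Lemma \ref{family}(c) now proves the first assertion.

For the second we may assume $\e<\frac14$. Integrating the tail bound controls the negative part of $Y_T$. The positive part is at most $Ck^{3/2}[u]_{[0,T]}$, whose $L^2$ norm is at most $Ck^{3/2}T$.
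\end{proof}

This does not yet show that $\Lambda_k$ is finite, because of the factor $T^\e$. The next step removes it.

\subsection{Joining two time intervals}

\begin{prop}\label{join}
There is $T_0$ such that for all integers $T\ge\max(k^9,T_0)$,
$$y(2T+L)\ge2y(T)-Ck^6T^{1/3}$$
for some integer $L$ with $1\le L\le Ck^2\log T$.
\end{prop}

\begin{proof}
Throughout, $T_0$ is taken large. Put
$$\Theta=T^3,\qquad R=T^{1/8},\qquad\delta=T^{-10},\qquad N=T^{C_1k^2},$$
where $C_1$ is a large integer fixed below. Let $L\le Ck^2\log T$ be an integer length allowed by Proposition \ref{connect}; then $L\le T$. Set $T'=2T+L$, and divide $[0,T']$ into consecutive intervals $I_1,I,I_2$ of lengths $T,L,T$. Write $G_i=G(u;I_i)$, and let
$$\mathcal G=\big\{R_{T'}\le R,\ \ \|G_1\|\ge e^{-T^2},\ \ \|G_2\|\ge e^{-T^2}\big\}.$$
By \eqref{RT}, stationarity and Proposition \ref{finite} with a small $\e$, we have $\P(\mathcal G^c)\le CT^{-10}$.

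Apply Lemma \ref{family} on $[0,T']$ with the middle interval $I$. On $\mathcal G$, consider
$$F(h)=G(u^h;[0,T'])=G(u^h;I_2)\,G(u^h;I)\,G_1 .$$

\medskip\noindent{\bf (A) Upper bound.} On $I_2$ the paths $u^h$ and $u$ differ by at most $CRe^{-\nu N/4}$. Since $Ck^{3/2}[u]_{I_2}\le T^2$, Lemma \ref{upper}(b) gives
\begin{equation}\label{future}
\|G(u^h;I_2)-G_2\|\le e^{-\nu N/8}\le N^{-1}\|G_2\| ,
\end{equation}
provided $C_1\ge3$. Together with Lemma \ref{upper}(a) on $I$, this yields
$$\sup\|F\|\le2\|G_1\|\|G_2\|\exp(Ck^{3/2}LR^2).$$

\medskip\noindent{\bf (B) A large value.} Lemma \ref{freq}, with $M=T^2$, provides unit vectors such that
$$G_1\phi_1=\|G_1\|\zeta,\qquad G_2^*\phi_2=\|G_2\|\psi,\qquad\langle A\zeta,\zeta\rangle,\ \langle A\psi,\psi\rangle\le\Theta .$$
Let $v$ be the path given by Proposition \ref{connect} for $\zeta$ and $\psi$, and let $h_*$ be given by Lemma \ref{family}(b) for this $v$. Then $\|G(v;I)\|\le C$, and Lemma \ref{upper}(b) gives
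$$\|G(u^{h_*};I)-G(v;I)\|\le Ck^{3/2}LR^2N^{-1/2}\le T^2N^{-1/2}.$$
Using \eqref{future} as well,
$$\|F(h_*)\|\ge|\langle F(h_*)\phi_1,\phi_2\rangle|\ge\|G_1\|\|G_2\|\big(T^{-Ck^2}-T^2N^{-1/2}-CN^{-1}\big).$$
The constants here do not depend on $C_1$. We fix $C_1$ so large that the bracket is at least $\frac12T^{-Ck^2}$.

\medskip\noindent{\bf (C) Conclusion.} By (A) and (B), Lemma \ref{remez} applies with $M=Ck^4R^2\log T$. The logarithm in \eqref{logs} is at most $Ck^2\log T$. So for all but a fraction $\delta$ of the real ball $\|h\|\le\eta$,
$$\|F(h)\|\ge\|G_1\|\|G_2\|\exp(-Ck^6T^{1/4}\log^2T).$$
For a path $f$ on $[0,T']$ define
$$Z(f)=\log\|G(f;I_1)\|+\log\|G(f;I_2)\|-\log\|G(f;[0,T'])\| .$$
We have $G(u^h;I_1)=G_1$ and $\|G(u^h;I_2)\|\le2\|G_2\|$. Hence $Z(u^h)\le Ck^6T^{1/3}$ for these $h$, and Lemma \ref{family}(c) gives
$$\P\big(Z(u)>Ck^6T^{1/3}\big)\le CT^{-10}.$$
Proposition \ref{finite} gives $(\E Z(u)^2)^{1/2}\le CT^2$. By the Cauchy--Schwarz inequality and stationarity,
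$$2y(T)-y(T')=\E Z(u)\le Ck^6T^{1/3}+CT^{-3}.\qedhere$$
\end{proof}

\subsection{Proof of Theorem 1 and Corollary 3}

Start with an integer $T_1=T\ge\max(k^9,T_0)$, and let $T_{j+1}=2T_j+L_j$, with $L_j$ given by Proposition \ref{join}. By Propositions \ref{finite} and \ref{join},
$$\frac{y(T_{j+1})}{T_{j+1}}-\frac{y(T_j)}{T_j}\ \ge\ -\frac{L_j}{T_{j+1}}\,\frac{|y(T_j)|}{T_j}-Ck^6T_j^{-2/3}\ \ge\ -C'k^6T_j^{-2/3}.$$
The $T_j$ grow at least geometrically. Summing over $j$ and using \eqref{king}, we obtain
\begin{equation}\label{rate}
0\le\frac{y(T)}T-(\Lambda_k+\kappa\Sigma_k)\le Ck^6T^{-2/3}\qquad\text{for all integers }T\ge\max(k^9,T_0).
\end{equation}
Take the least such $T$. The right side of \eqref{rate} is then bounded, and $|y(T)|/T\le C_\e k^{3/2+10\e}$ by Proposition \ref{finite}. As $\e$ is arbitrary, this proves the formula for $\Lambda_k$. In particular every $\lambda_k$ is finite.

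Since the exponents decrease, for $1\le j<k$ we have
$$\frac{\Lambda_{k+j}-\Lambda_k}j\le\lambda_k\le\frac{\Lambda_k-\Lambda_{k-j}}j .$$
Both sides equal $-\kappa k/\pi+O(j+k^{3/2+\e}/j)$. The choice $j=\lfloor k^{3/4}\rfloor$ gives the formula for $\lambda_k$. Corollary 3 follows by inverting it. \qed

\subsection{Proof of Theorem 2}

We first check that Proposition \ref{finite} and \eqref{rate} hold for the $n$th truncation whenever $n\ge Ck$, with constants independent of $n$.

The bound \eqref{mom} is proved by energy estimates that are unaffected by truncation and are locally uniform in $\nu$. The inequalities \eqref{bil} are also unaffected, so Section 2 carries over. In Section 3 we replace $\Pi_N$ by $\Pi_{\min(N,n)}$ and take admissible paths in the range of $\Pi_n$. In Lemma \ref{pulse}, the terms with $|l'+p|>n$ drop out. In Lemma \ref{word} we have $|j_i|\le n$, and the points $m_i$ and the jumps $m_i-l_i$ and $j_i-m_i$ have length at most $n/2+Ck\le n$. Thus every mode used is present in the truncation, and the remaining arguments apply as written.

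Now let $(\nu_i,\kappa_i,n_i)\to(\nu,\kappa,\infty)$, where $n_i=\infty$ is allowed. Attach the index $i$ to the corresponding objects. By the uniformity of \eqref{rate}, it suffices to show that $y_i(T)\to y(T)$ for fixed $k$ and $T$.

By \eqref{RT}, the stationary solutions $u_i$ are tight in $C([0,T'];H^3)$ for every $T'$. Any limit point is a stationary solution of \eqref{NS}. By uniqueness of the stationary measure, $u_i\to u$ in law.

Next, suppose $v_i\to v$ in $C([0,T];H^3)$. We claim that the truncated solution operators, extended by zero, converge in norm to $J(v;[0,T])$. For each $t>0$, $e^{\kappa_it\Delta}\Pi_{n_i}\to e^{\kappa t\Delta}$ in norm as operators $H^0\to H^0$ and $H^{-1}\to H^0$. Their norms are at most $1$ and $Ct^{-1/2}$ respectively. Also $K(v_i)\to K(v)$ uniformly in time as operators $H^0\to H^{-1}$. Duhamel's formula and Gronwall's inequality for a weakly singular kernel prove the claim.

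It follows that $Y_{T,i}\to Y_T$ in law. These variables are bounded in $L^2$ by Proposition \ref{finite}, so their means converge. Hence $\Lambda_{k,i}\to\Lambda_k$ for every $k$, and the same holds for $\lambda_k=\Lambda_k-\Lambda_{k-1}$. \qed

\section*{Appendix}

We use Cartan's estimate in the following form \cite[Lecture 11]{Le}. Let $f$ be holomorphic near the disc $|z|\le6$, with $|f|\le e^M|f(0)|$ there and $M\ge1$. Then for $0<s\le\frac12$,
$$|f(z)|\ge|f(0)|\,e^{-CM\log(1/s)}$$
for all $|z|\le1$ outside a union of discs whose diameters sum to at most $s$.

The passage to several variables along rays is due to Brudnyi and Ganzburg \cite{BG}.

\begin{proof}[Proof of Lemma \ref{remez}]
We may assume $F(h_*)\ne0$. Each time we apply Cartan's estimate, we first compose $F$ with a functional that norms its value at the center.

We begin by finding a real point where $F$ is large. Write $h_*=p+iq$, where $p,q\in V$ have norm at most $2R$. Apply the estimate to $z\mapsto F(h_*+2zq)$ with $s=\frac14$. The segment $\{x-\frac i2:|x|\le\frac12\}$ corresponds to real arguments of $F$, and it is not covered by the exceptional discs. So there is $h_1\in V$ with $\|h_1\|\le4R$ and $\|F(h_1)\|\ge e^{-CM}\|F(h_*)\|$.

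The real ball of radius $\eta$ lies within distance $5R$ of $h_1$. For a unit vector $\xi\in V$, apply the estimate to $z\mapsto F(h_1+5Rz\xi)$. We find that
\begin{equation}\label{ray}
\|F(h_1+t\xi)\|\ge\|F(h_*)\|\,e^{-CM\log(1/s)}
\end{equation}
for all $t\in[0,5R]$ outside a set of length $5Rs$.

Use polar coordinates about $h_1$, with radial weight $t^{d-1}dt$, and let $0<\ell<\eta$. Suppose a ray meets the ball in a segment $[t_1,t_2]$ of length at least $\ell$. This segment has weight at least $t_2^{d-1}\ell/d$. Its exceptional part has weight at most $5Rs\,t_2^{d-1}$, which is a fraction at most $5Rsd/\ell$ of the segment. Points on shorter segments lie within $\ell$ of the boundary of the ball, and such points form a fraction at most $d\ell/\eta$ of the ball.

Take $\ell=\delta\eta/(2d)$ and $s=\delta\ell/(10Rd)$. Then \eqref{ray} fails on a fraction at most $\delta$ of the ball, and $\log(1/s)\le C\log(dR/\eta\delta)$.
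\end{proof}

\end{document}
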